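\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title[Isoperimetric inequalities along the Ricci flow]{Entropy formulas and isoperimetric inequalities along the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform isoperimetric inequality, or equivalently an $L^1$ Sobolev inequality, along every Ricci flow on a closed manifold over a finite time interval. It holds in all dimensions and needs no curvature assumption. It has the form of the Michael--Simon inequality, with the square root of the scalar curvature in place of the mean curvature. Its constant is given by the pointed Nash entropy and is asymptotically optimal as the dimension tends to infinity. We also treat ancient flows and all complete gradient shrinking solitons. The proof rests on new entropy formulas. In particular, when $R>0$ the functional $\int(|\nabla f|^2+R)^{p/2}e^{-f}dV$ is monotone for every $1\le p\le2$, the case $p=2$ being Perelman's. For $p=1$ we find the corresponding pointwise differential Harnack inequality.
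\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction and main results}

Let $(M^n,g(t))$, $n\ge2$, be a solution of the Ricci flow $\partial_tg=-2\Ric$ on a closed manifold, with scalar curvature $R$. In \cite{P}, Perelman studied positive solutions $u=e^{-f}$ of the conjugate heat equation
\begin{equation}\label{conj}
\partial_tu=-\Delta u+Ru,\qquad \int_Mu\,dV=1,
\end{equation}
through the functionals
\[
N=\int_Mfu\,dV,\qquad \F=\int_M(|\nabla f|^2+R)u\,dV,\qquad
\W=\tau\F+N-\frac n2\ln(4\pi\tau)-n .
\]
As usual, $\mu(g,\tau)$ denotes the infimum of $\W$ over all probability densities, and $\nu(g)=\inf_{\tau>0}\mu(g,\tau)$.

\medskip
\noindent{\bf Theorem (Perelman \cite{P})}\quad{\em
Along \eqref{conj},
\begin{equation}\label{perelman}
\frac{dN}{dt}=-\F,\qquad \frac{d\F}{dt}=2\int_M|\Ric+\nabla^2f|^2u\,dV\ge\frac2n\F^2 ,
\end{equation}
and $\W$ is nondecreasing if $d\tau/dt=-1$.}
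\medskip

Ni \cite{Ni} carried these formulas over to the linear heat equation on manifolds with $\Ric\ge0$. Prompted by the absence of any curvature hypothesis in Perelman's work, Li and Xu \cite{LX} obtained entropy formulas and differential Harnack inequalities on every closed manifold, in terms of a lower bound $\Ric\ge-k$. On a fixed manifold such a bound controls more than quadratic entropies. It also controls the growth of $\int|\nabla u|$ under the heat equation, and this leads to isoperimetric inequalities, see \cite{Le,BL}. Along the Ricci flow there is in general no uniform lower bound for the Ricci curvature. What Perelman's theorem gives there is an inequality of $L^2$ type.

\medskip
\noindent{\bf Theorem (Q. S. Zhang \cite{Z}, R. Ye \cite{Y1})}\quad{\em
Let $g(t)$, $0\le t<T<\infty$, be a Ricci flow on a closed manifold of dimension $n\ge3$. There are constants $A,\Lambda$, depending only on $g(0)$ and $T$, such that for all $t$ and all smooth $\phi$,
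\[
\Big(\int_M|\phi|^{\frac{2n}{n-2}}dV\Big)^{\frac{n-2}n}\le A\int_M\big(4|\nabla\phi|^2+(R+\Lambda)\phi^2\big)dV .
\]}

An $L^2$ Sobolev inequality does not imply an isoperimetric one \cite{CL}. Hamilton \cite{H} proved an isoperimetric estimate for the Ricci flow on the two-sphere. Tian and Zhang \cite{TZ} proved one for the normalized K\"ahler--Ricci flow on Fano manifolds, where the scalar curvature and the Ricci potential are bounded. Ye \cite{Y2} obtained $W^{1,q}$ Sobolev inequalities for $1<q<2$ which involve a lower bound for the Ricci curvature. Recently Koirala \cite{K} proved a Gaussian isoperimetric inequality for the conjugate heat kernel measures of a Ricci flow; see also \cite{Li}. For the Riemannian measure the following question has, to our knowledge, remained open: {\em does every Ricci flow satisfy a uniform isoperimetric inequality, and is there an entropy formula behind it?}

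Both answers are yes. Here is our first main theorem.

\begin{theo}\label{global}
Let $g(t)$, $0\le t<T<\infty$, be a Ricci flow on a closed manifold $M^n$. There are constants $A,\Lambda$, depending only on $g(0)$ and $T$, such that $R+\Lambda>0$ and, for all $t$ and all smooth $\phi$,
\begin{equation}\label{sobolev}
\Big(\int_M|\phi|^{\frac n{n-1}}dV\Big)^{\frac{n-1}n}\le A\int_M\big(|\nabla\phi|+\sqrt{R+\Lambda}\,|\phi|\big)dV .
\end{equation}
Equivalently, every domain $E$ with smooth boundary satisfies
\begin{equation}\label{iso}
|E|^{\frac{n-1}n}\le A\Big(|\partial E|+\int_E\sqrt{R+\Lambda}\,dV\Big).
\end{equation}
If $R>0$ at $t=0$, one may take $\Lambda=0$.
\end{theo}

Curvature enters \eqref{iso} only through the scalar curvature of $E$ itself at the given time. Taking $E=M$ on a shrinking sphere shows that this term is needed and that the power $\frac12$ cannot be lowered.

\begin{coro}\label{cor1}
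In the setting of Theorem \ref{global}, the following hold for all $t$.
\begin{enumerate}
\item If $\int_E(R+\Lambda)^{n/2}dV\le(2A)^{-n}$, then $|E|^{\frac{n-1}n}\le2A|\partial E|$.
\item For $1\le q<n$,
\[
\|\phi\|_{\frac{nq}{n-q}}\le A\Big(\frac{q(n-1)}{n-q}\|\nabla\phi\|_q+\big\|\sqrt{R+\Lambda}\,\phi\big\|_q\Big).
\]
\end{enumerate}
\end{coro}

The case $q=2$ is the theorem of Zhang and Ye. Applying (1) to geodesic balls and integrating in the radius gives Perelman's no local collapsing theorem.

Theorem \ref{global} follows from a local, scale invariant inequality with explicit constants. Let $K_y(\cdot,t)$, $t<t_0$, be the fundamental solution of \eqref{conj} with pole $(y,t_0)$. The pointed Nash entropy \cite{HN,Ba} is
\[
\N_y(\tau)=-\int_MK_y\ln K_y\,dV\Big|_{t=t_0-\tau}-\frac n2\ln(4\pi e\tau).
\]
Define
\begin{equation}\label{cn}
c_n=\sqrt{2\pi en}\;e^{-b_n/n},\qquad
b_n=n\int_1^2\ln\Big(1+\frac4{n(p-1)(2-p)}\Big)\frac{dp}{p^2}.
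\end{equation}
We shall see that $0<b_n\le5+5\ln(1+\frac n4)$.

\begin{theo}\label{local}
Let $g(t)$, $t_0-\tau\le t\le t_0$, be a Ricci flow on a closed manifold $M^n$. Let $k\ge0$ be any constant with $R\ge-k$, and put $\Lambda=7k+\frac{2n}\tau$. At time $t_0$, every Lipschitz function $u\ge0$ with $\int_Mu\,dV=1$ satisfies
\begin{equation}\label{logsob}
\int_M\big(\ln u(y)+\N_y(\tau)\big)u(y)\,dV\le n\ln\Big(\frac1{c_n}\int_M\sqrt{|\nabla u|^2+(R+\Lambda)u^2}\,dV\Big),
\end{equation}
and every domain $E$ with smooth boundary satisfies
\begin{equation}\label{localiso}
|\partial E|+\int_E\sqrt{R+\Lambda}\,dV\ge c_n\exp\Big(\frac1{n|E|}\int_E\N_y(\tau)\,dV\Big)|E|^{\frac{n-1}n}.
\end{equation}
\end{theo}

\begin{rema}
If the flow exists on $[t_0-2\tau,t_0]$, then $k=\frac n{2\tau}$ is admissible, so one can take $\Lambda=\frac{6n}\tau$ for every flow. An $L^2$ Sobolev inequality in terms of the pointed Nash entropy is due to Chan, Ma and Zhang \cite{CMZ2}.
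\end{rema}

For ancient flows the term $\Lambda$ disappears. On a noncompact manifold, $\mu$ and $\nu$ are defined using densities $u=w^2$ with $w\in C_c^\infty(M)$.

\begin{theo}\label{ancient}
Let $(M^n,g(t))$, $t\le0$, be a complete ancient Ricci flow which either has bounded curvature on compact time intervals or is generated by a gradient shrinking soliton. Suppose $\nu_0=\inf_{t\le0}\nu(g(t))>-\infty$. Then for all $t\le0$ and $\phi\in C_c^\infty(M)$,
\begin{equation}\label{MS}
\int_M\big(|\nabla\phi|+\sqrt R\,|\phi|\big)dV\ge c_ne^{\nu_0/n}\Big(\int_M|\phi|^{\frac n{n-1}}dV\Big)^{\frac{n-1}n}.
\end{equation}
In particular, \eqref{MS} holds on every complete gradient shrinking soliton, with $\nu_0$ the entropy of the soliton.
\end{theo}

\begin{rema}
The $L^2$ versions are due to Chan--Ma--Zhang \cite{CMZ1} for ancient flows and to Li--Wang \cite{LW} for solitons. Inequality \eqref{MS} is an intrinsic counterpart of the Michael--Simon inequality \cite{MS,Br}.

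On $\mathbb R^n$ the best constant is $n\omega_n^{1/n}$, where $\omega_n$ is the volume of the unit ball, and $c_n/(n\omega_n^{1/n})\to1$ as $n\to\infty$. For $\phi\equiv1$ on a closed Einstein manifold with $R>0$, \eqref{MS} reads $\sqrt{2\pi en}\ge c_n$. So the coefficients of both terms on the left are asymptotically optimal. We do not know whether $c_n$ can be replaced by $n\omega_n^{1/n}$ in each fixed dimension.
\end{rema}

The main tool is our second main theorem. It shows that Perelman's $\F$ belongs to an infinite dimensional family of monotone functionals, some of which grow only linearly in $\nabla u$.

\begin{theo}\label{entropy}
Let $g(t)$, $0\le t<T$, be a Ricci flow on a closed manifold, let $u=e^{-f}$ solve \eqref{conj}, let $k$ be a constant, and put
\[
X=|\nabla f|^2+R+k,\qquad S=\Ric+\nabla^2f,\qquad B=\nabla R-2\Ric(\nabla f).
\]
For every function $\psi$ which is smooth on the range of $X$,
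\begin{equation}\label{formula}
\frac d{dt}\int_M\psi(X)u\,dV=\int_M\Big[2\psi'(X)|S|^2+\psi''(X)\big(4|S(\nabla f)|^2-|B|^2\big)\Big]u\,dV .
\end{equation}
In particular, if $R+k>0$ at $t=0$, then for each $1\le p\le2$ the functional
\[
\F_p=\int_M\big(|\nabla f|^2+R+k\big)^{p/2}e^{-f}dV
\]
is nondecreasing, and its derivative is positive unless $\Ric+\nabla^2f\equiv0$.
\end{theo}

Both $S$ and $B$ vanish on a gradient steady soliton with potential $f$. At the endpoint $p=1$, the monotone quantity is $\F_1=\int_M\sqrt{|\nabla u|^2+(R+k)u^2}\,dV$. This has the following dimension free consequence.

\begin{coro}\label{cheeger}
Suppose $R+k>0$ at $t=0$. For $1\le p\le2$, the infimum $\lambda_p(t)$ of $\F_p$ over smooth positive probability densities is nondecreasing in $t$. The Cheeger type constant
\[
h(t)=\inf_E\frac1{|E|}\Big(|\partial E|+\int_E\sqrt{R+k}\,dV\Big)
\]
satisfies $h(t_2)\ge h(t_1)/\sqrt2$ whenever $t_2\ge t_1$.
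\end{coro}

\begin{rema}
A different family of monotone functionals, quadratic in $\nabla f$, was found by J.-F. Li \cite{JL}. Li and Xu \cite{LX} stress that an entropy formula should come from a pointwise differential Harnack inequality. For $\F_1$ we give one in Theorem \ref{harnack}.
\end{rema}

The paper is organized as follows. Section \ref{sec formula} proves Theorem \ref{entropy} and a lower bound for the derivative of $\F_p$. Section \ref{sec harnack} contains the pointwise inequality. In Section \ref{sec exponent} we let $p$ increase from $1$ to $2$ backward in time, in the manner of Gross \cite{G}, and so compare $\F_1$ with Perelman's $\W$ at an earlier time. Theorems \ref{global} and \ref{local} are proved in Section \ref{sec iso}, and Theorem \ref{ancient} in Section \ref{sec ancient}. The known results that we use are stated in the Appendix.

Integrals are taken over $M$ with respect to $dV=dV_{g(t)}$ unless otherwise indicated.

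\section{\bf A family of entropy formulas}\label{sec formula}

Let $u=e^{-f}$ solve the conjugate heat equation, so that
\begin{equation}\label{ft}
f_t=-\Delta f+|\nabla f|^2-R .
\end{equation}
We use the operators
\[
\Box=\partial_t-\Delta,\qquad \LL=\partial_t+\Delta-2\langle\nabla f,\nabla\,\cdot\,\rangle,\qquad
\dv_fV=\dv V-\langle V,\nabla f\rangle .
\]
Then $u\dv_fV=\dv(uV)$ and $(\partial_t+\Delta-R)(\phi u)=u\LL\phi$. Since $\partial_tdV=-R\,dV$, for smooth $\phi$ and for smooth $\zeta$ with compact support in space we have
\begin{equation}\label{ddt}
\frac d{dt}\int\zeta\phi u=\int(\zeta\LL\phi+\phi\,\Box\zeta)u .
\end{equation}
On a closed manifold we take $\zeta\equiv1$. The next two lemmas are pointwise and hold on any Ricci flow.

\begin{lemm}\label{lem1}
With $X,S,B$ as in Theorem \ref{entropy},
\begin{align}
\LL f&=-(X-k),\label{Lf}\\
\nabla X&=2S(\nabla f)+B,\label{gradX}\\
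\LL X&=2|S|^2+2\dv_fB,\label{LX}\\
\LL\psi(X)&=2\psi'|S|^2+\psi''\big(4|S(\nabla f)|^2-|B|^2\big)+2\dv_f(\psi'B).\label{Lpsi}
\end{align}
\end{lemm}

\begin{proof}
The first identity is \eqref{ft}, and the second follows from the definitions. By \eqref{ft}, the Bochner formula and $\partial_tg^{ij}=2R^{ij}$,
\[
\LL|\nabla f|^2=2|\nabla^2f|^2+4\Ric(\nabla f,\nabla f)-2\langle\nabla R,\nabla f\rangle .
\]
Since $\Box R=2|\Ric|^2$,
\[
\LL R=2\Delta R+2|\Ric|^2-2\langle\nabla R,\nabla f\rangle .
\]
The contracted Bianchi identity gives
\[
\dv_fB=\Delta R-2\langle\nabla R,\nabla f\rangle-2\langle\Ric,\nabla^2f\rangle+2\Ric(\nabla f,\nabla f).
\]
These three formulas yield \eqref{LX}. Finally,
\begin{align*}
\LL\psi(X)&=\psi'\LL X+\psi''|\nabla X|^2\\
&=2\psi'|S|^2+2\dv_f(\psi'B)+\psi''\big(|\nabla X|^2-2\langle\nabla X,B\rangle\big).
\end{align*}
The last bracket is $|\nabla X-B|^2-|B|^2$, so \eqref{Lpsi} follows from \eqref{gradX}.
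\end{proof}

Now suppose $R+k>0$, and put
\[
\xi=\frac{\nabla f}{\sqrt X},\qquad \beta=\frac B{2\sqrt X}.
\]
Note that $|\xi|<1$. For $1\le p\le2$ define
\begin{align*}
Q_p&=|S|^2-(2-p)|S(\xi)|^2+(2-p)|\beta|^2,\\
Z_p&=\tr S+pS(\xi,\xi)+p\langle\beta,\xi\rangle .
\end{align*}

\begin{lemm}\label{lem2}
For $1\le p\le2$ we have $Q_p\ge(1-|\xi|^2)|S|^2+(2-p)|\beta|^2$, and
\begin{align}
\LL X^{p/2}&=pX^{p/2-1}Q_p+2p\dv_f\big(X^{(p-1)/2}\beta\big),\label{Lp}\\
\dv_f\big(X^{p/2}\nabla f\big)&=X^{p/2}(Z_p-X+k).\label{divp}
\end{align}
If $1<p<2$, then
\begin{equation}\label{CS}
Z_p^2\le m_pQ_p,\qquad\text{where}\quad m_p=n+\frac4{(p-1)(2-p)} .
\end{equation}
\end{lemm}

\begin{proof}
The lower bound for $Q_p$ follows from $|S(\xi)|\le|S||\xi|$. Identity \eqref{Lp} is \eqref{Lpsi} with $\psi=X^{p/2}$. For \eqref{divp}, use $\dv_f\nabla f=\tr S-X+k$ together with
\[
\langle\nabla X^{p/2},\nabla f\rangle=pX^{p/2}\big(S(\xi,\xi)+\langle\beta,\xi\rangle\big),
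\]
which comes from \eqref{gradX}.

Choose an orthonormal frame in which $\xi=|\xi|e_1$. Then
\begin{align*}
|Z_p|&\le(p+1)|S_{11}|+\sum_{i\ge2}|S_{ii}|+p|\beta_1|,\\
Q_p&\ge(p-1)S_{11}^2+\sum_{i\ge2}S_{ii}^2+(2-p)\beta_1^2 .
\end{align*}
By the Cauchy--Schwarz inequality, \eqref{CS} holds with the constant
\[
\frac{(p+1)^2}{p-1}+(n-1)+\frac{p^2}{2-p}=n+\frac4{p-1}+\frac4{2-p}=m_p.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{entropy}]
Formula \eqref{formula} follows from \eqref{ddt} and \eqref{Lpsi}. The condition $R+k>0$ is preserved by the flow, and \eqref{Lp} gives
\begin{equation}\label{dFp}
\frac{d\F_p}{dt}=p\int X^{p/2-1}Q_p\,u .
\end{equation}
The remaining assertions follow from the lower bound for $Q_p$ in Lemma \ref{lem2}.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cheeger}]
Given a smooth positive probability density at time $t_2$, solve \eqref{conj} back to time $t_1$. Then $\F_p(t_2)\ge\F_p(t_1)\ge\lambda_p(t_1)$, so $\lambda_p$ is nondecreasing. For $a,b\ge0$ we have $(a+b)/\sqrt2\le\sqrt{a^2+b^2}\le a+b$. Hence the coarea formula gives $\lambda_1\ge h/\sqrt2$, and smoothing characteristic functions gives $\lambda_1\le h$.
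\end{proof}

We shall need the following quantitative form of the monotonicity. The notation $\F_q=\int X^{q/2}u$ is used for all $q\ge1$.

\begin{prop}\label{dissip}
If $M$ is closed, $R+k>0$ and $1<p<2$, then
\[
\frac{d\F_p}{dt}\ge\frac p{m_p}\big(\F_{p+2}-2k\F_p\big).
\]
\end{prop}

\begin{proof}
By \eqref{CS}, $m_pQ_p\ge Z_p^2\ge2XZ_p-X^2$. Together with \eqref{divp}, this gives
\begin{equation}\label{pointdiss}
m_pX^{p/2-1}Q_p\ge X^{p/2}(X-2k)+2\dv_f\big(X^{p/2}\nabla f\big).
\end{equation}
Integrate against $u$ and use \eqref{dFp}.
\end{proof}

\begin{rema}
Consider a general flow $\partial_tg=-2\sigma$. Replace $\Ric$ and $R$ by $\sigma$ and $\tr\sigma$ in \eqref{conj} and in the definitions of $X,S,B$. The same computation gives \eqref{LX} with the extra term $\mathcal D(\nabla f)$ on the right, where
\[
\mathcal D(V)=\Box\tr\sigma-2|\sigma|^2+4\dv\sigma(V)-2\langle\nabla\tr\sigma,V\rangle+2(\Ric-\sigma)(V,V)
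\]
is the quantity introduced by M\"uller \cite{M}. So the monotonicity of $\F_p$ and Proposition \ref{dissip} hold whenever $\mathcal D\ge0$. This includes $g(t)=(1+2\kappa t)g_0$ with $\Ric(g_0)\ge-\kappa$, which after a change of time is the setting of the linear heat equation in \cite{LX}.
\end{rema}

\section{\bf A pointwise differential Harnack inequality}\label{sec harnack}

Let $Y$ be a one-form which solves the Hodge heat equation $\partial_tY=\Delta Y-\Ric(Y)$ along the Ricci flow, where $\Delta$ is the rough Laplacian. An example is $Y=dv$ with $\Box v=0$. We have
\begin{equation}\label{Yeq}
\Box|Y|^2=-2|\nabla Y|^2,\qquad \Box\dv Y=2\langle\Ric,\nabla Y\rangle .
\end{equation}
In the first identity the Ricci term cancels against the variation of the metric. The second holds because the divergence commutes with the Hodge Laplacian and $g^{ij}\partial_t\Gamma_{ij}^l=0$. For $Y=dv$, Bamler and Zhang \cite{BZ} combined the second identity with $\Box R=2|\Ric|^2$ to estimate $\Delta v$. We combine the same ingredients differently.

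\begin{theo}\label{harnack}
Let $g(t)$, $0\le t<T$, be a Ricci flow on a closed manifold, and let $Y$ be as above with $|Y|<1$ at $t=0$. If $R+k>0$ at $t=0$, then
\begin{equation}\label{super}
\Box\Big(\dv Y+\sqrt{(R+k)(1-|Y|^2)}\Big)\ge0 .
\end{equation}
Moreover, for all $t>0$,
\begin{equation}\label{LYH}
(\dv Y)^2\le\Big(R+\frac n{2t}\Big)\big(1-|Y|^2\big).
\end{equation}
\end{theo}

\begin{proof}
The functions $a=R+k$ and $b=1-|Y|^2$ stay positive by the maximum principle. Since $\sqrt{ab}$ is a concave function of $(a,b)$,
\[
\Box\sqrt{ab}\ge\frac12\sqrt{\frac ba}\,\Box a+\frac12\sqrt{\frac ab}\,\Box b
=\sqrt{\frac ba}\,|\Ric|^2+\sqrt{\frac ab}\,|\nabla Y|^2\ge2|\Ric||\nabla Y| .
\]
With \eqref{Yeq}, this proves \eqref{super}.

For $\lambda\in\mathbb R$ let $H=t^2R+\frac{nt}2+2\lambda t\dv Y+\lambda^2(1-|Y|^2)$. By \eqref{Yeq},
\[
\Box H=2\Big|t\Ric+\frac g2+\lambda\nabla Y\Big|^2 .
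\]
As $H\ge0$ at $t=0$, we get $H\ge0$ for all $t$ and all $\lambda$. So its discriminant in $\lambda$ is nonpositive, which is \eqref{LYH}.
\end{proof}

\begin{rema}
Inequality \eqref{super} gives a second proof that $\F_1$ is monotone. Take $Y=df/\sqrt X$ at a time $t_1$. By \eqref{super}, the quantity
\[
\int\big(\dv Y+\sqrt{ab}\,\big)u=\int\Big(\langle Y,df\rangle+\sqrt{R+k}\,\sqrt{1-|Y|^2}\Big)u
\]
is nondecreasing. It equals $\F_1$ at $t_1$, and it is at most $\F_1$ afterwards by the Cauchy--Schwarz inequality.
\end{rema}

\section{\bf An entropy with variable exponent}\label{sec exponent}

The following proposition compares an entropy of linear growth with Perelman's $\W$.

\begin{prop}\label{key}
Let $r>0$ and $k\ge0$. Let $g(t)$, $t_0-nr^2\le t\le t_0$, be a Ricci flow on a closed manifold with $R+k>0$, and let $u=e^{-f}$ solve \eqref{conj}. There is a number $s_*\in(0,nr^2)$, depending only on $n,k,r$, such that
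\begin{equation}\label{key1}
\big(N+nr\F_1\big)(t_0)\ge\big(N+\tau_*\F_2\big)(t_0-s_*),
\end{equation}
where
\begin{equation}\label{taustar}
\tau_*=\frac{nr^2}2\exp\Big(1-\frac{2b_n}n-2ekr^2\Big).
\end{equation}
\end{prop}

\begin{proof}
For $0\le\theta\le\frac12$ put $p=\frac1{1-\theta}$, so that $p$ runs from $1$ to $2$ and $dp=p^2d\theta$. For $0<\theta<\frac12$ put $\alpha=n/m_p\in(0,1)$. By \eqref{cn},
\[
\int_0^{1/2}\ln\alpha\,d\theta=-\frac{b_n}n .
\]
Define a length $a(\theta)$ and an elapsed time $s(\theta)$ by
\begin{equation}\label{schedule}
(\ln a)'=1+\ln\alpha-2ekr^2,\quad a(0)=r,\qquad
s'=na^2\alpha^{\frac2p-1},\quad s(0)=0 .
\end{equation}
Both are continuous on $[0,\frac12]$ and smooth in the interior. We have $a^2\le r^2e^{2\theta}\le er^2$, and hence $s_*:=s(\frac12)\le\frac{e-1}2nr^2<nr^2$. Also $\tau_*=\frac n2a(\frac12)^2$.

Let $x=(a^2X)^{p/2}$, and consider
\begin{equation}\label{G}
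\mathcal G(\theta)=\int\Big(f+\frac np\,x\Big)u\,dV\Big|_{t=t_0-s(\theta)} .
\end{equation}
This function is continuous on $[0,\frac12]$, and its values at $0$ and $\frac12$ are the left and right sides of \eqref{key1}. It remains to show that $\mathcal G'\le0$ on $(0,\frac12)$.

For fixed $X$, using $(1/p)'=-1$ and $p'=p^2$, we find
\[
\frac\partial{\partial\theta}\Big(\frac np\,x\Big)=nx\big(\ln x-1+(\ln a)'\big)=nx\big(\ln(\alpha x)-2ekr^2\big).
\]
By \eqref{Lf} and Proposition \ref{dissip}, the change of the time variable contributes at most
\[
s'\int\big(X-\alpha xX+2k\alpha x\big)u
\]
to $\mathcal G'$. By \eqref{schedule},
\[
s'X=nx(\alpha x)^{\frac2p-1},\qquad 2k\alpha s'\le2nka^2\le2nekr^2 .
\]
Writing $z=\alpha x$, we obtain
\[
\mathcal G'\le n\int x\Big(\ln z+z^{\frac2p-1}(1-z)\Big)u .
\]
Since $\frac2p-1\ge0$, we have $z^{\frac2p-1}(1-z)\le1-z\le-\ln z$ for all $z>0$. Hence $\mathcal G'\le0$.
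\end{proof}

By \eqref{cn} and \eqref{taustar}, $\frac n2\ln(4\pi\tau_*)=n\ln(c_nr)-nekr^2$. So \eqref{key1} can be written as
\begin{equation}\label{key2}
\int u\ln u\,\Big|_{t=t_0}+\W_*\le n\Big(r\F_1(t_0)-1-\ln(c_nr)+ekr^2\Big),
\end{equation}
where
\[
\W_*=\big(N+\tau_*\F_2\big)(t_0-s_*)-\frac n2\ln(4\pi\tau_*)-n .
\]
Since $\F_2=\F+k$, we have $\W_*\ge\mu(g(t_0-s_*),\tau_*)$.

We finish this section with the bound for $b_n$ stated in the introduction. With $c=4/n$,
\[
\frac{m_p}n\le\Big(1+\frac c{p-1}\Big)\Big(1+\frac c{2-p}\Big),
\]
and $(1+y)^{-2}+(2-y)^{-2}\le\frac54$ for $0\le y\le1$. Therefore
\begin{align*}
b_n\le\frac{5n}4\int_0^1\ln\Big(1+\frac cy\Big)dy
&=\frac{5n}4\Big(\ln(1+c)+c\ln\Big(1+\frac1c\Big)\Big)\\
&\le5+5\ln\Big(1+\frac n4\Big).
\end{align*}

\section{\bf Isoperimetric and Sobolev inequalities}\label{sec iso}

To localize \eqref{key2}, we bound $\W_*$ from below by the pointed Nash entropy.

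\begin{lemm}\label{nash}
In the setting of Proposition \ref{key}, suppose that the flow and $u$ are defined on $[t_0-\tau,t_0]$, where $\tau\ge nr^2$. Put $\overline\N=\int\N_y(\tau)u(y,t_0)\,dV_{g(t_0)}(y)$. Then
\[
\W_*\ge\overline\N-\frac{n\tau_*}{2\tau}.
\]
\end{lemm}

\begin{proof}
We have $u(\cdot,t)=\int K_y(\cdot,t)u(y,t_0)\,dV_{g(t_0)}(y)$, and $-u\ln u$ is concave in $u$. Jensen's inequality gives
\[
N(t_0-\tau)\ge\overline\N+\frac n2\ln(4\pi e\tau).
\]
Let $t_*=t_0-s_*$ and $J=\F_2(t_*)$, so that $J>0$ and $\F(t_*)\le J$. By \eqref{perelman} and ODE comparison, $\F(t_*-s)\le J/(1+2Js/n)$ for $0\le s\le\tau-s_*$. Hence
\begin{align*}
N(t_0-\tau)-N(t_*)&\le\frac n2\ln\Big(1+\frac{2\tau J}n\Big)\\
&\le\frac n2\Big(\ln\frac\tau{\tau_*}-1+\frac{\tau_*}\tau\Big)+\tau_*J .
\end{align*}
In the last step we bounded the logarithm by its tangent line at $\tau/\tau_*$. Combining the two estimates proves the lemma.
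\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{local}]
Replacing $k$ by $k+\varepsilon$ and letting $\varepsilon\to0$ at the end, we may assume $R+k>0$. By approximation we may also assume that $u$ is smooth and positive. Extend $u$ to a solution of \eqref{conj} on $[t_0-\tau,t_0]$, and put
\[
V=\F_1(t_0),\qquad \kappa=2ek+\frac{en}{2\tau},\qquad r=(V^2+\kappa)^{-1/2}.
\]
Then $nr^2\le2\tau/e<\tau$, so Proposition \ref{key} and Lemma \ref{nash} apply. Since $\tau_*\le enr^2/2$, we get from \eqref{key2} that
\[
\int u\ln u+\overline\N\le n\Big(rV-1+\frac{\kappa r^2}2-\ln(c_nr)\Big)\le-n\ln(c_nr).
\]
The last inequality holds because $rV=\sqrt{1-\kappa r^2}\le1-\kappa r^2/2$. By Jensen's inequality for the convex function $y\mapsto\sqrt{y^2+\kappa}$,
\[
\frac1r=\sqrt{V^2+\kappa}\le\int\sqrt{X+\kappa}\;u=\int\sqrt{|\nabla u|^2+(R+k+\kappa)u^2}.
\]
As $k+\kappa\le\Lambda$, this proves \eqref{logsob}.

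Next apply \eqref{logsob} to the function $(1-d(\cdot,E)/\varepsilon)_+$, normalized to have integral one, and use $\sqrt{a^2+b^2}\le a+b$. As $\varepsilon\to0$, $\int u\ln u\to-\ln|E|$ and $\int|\nabla u|\to|\partial E|/|E|$. This gives \eqref{localiso}.
\end{proof}

We recall the standard passage from sets to functions. Suppose $w\ge0$ is continuous and $|E|^{\frac{n-1}n}\le A(|\partial E|+\int_Ew)$ for all bounded open sets $E$ with smooth boundary. For $\phi\in C_c^\infty(M)$, Minkowski's inequality, Sard's theorem and the coarea formula give
\begin{equation}\label{coarea}
\|\phi\|_{\frac n{n-1}}\le\int_0^\infty\big|\{|\phi|>\lambda\}\big|^{\frac{n-1}n}d\lambda\le A\int\big(|\nabla\phi|+w|\phi|\big).
\end{equation}
Connectedness of $E$ was not used in the proof of \eqref{localiso}, so this argument applies.

\begin{proof}[\bf Proof of Theorem \ref{global}]
Let $k=\max\{0,-\min R(\cdot,0)\}$. For $T/2\le t_0<T$, apply Theorem \ref{local} with $\tau=t_0$. By Theorem A.2,
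\[
\N_y(t_0)\ge\mu(g(0),t_0)\ge\mu_0:=\inf_{T/2\le\tau\le T}\mu(g(0),\tau)>-\infty .
\]
So \eqref{iso} holds at these times with $A=c_n^{-1}e^{-\mu_0/n}$ and $\Lambda=7k+4n/T$.

The metrics $g(t)$, $0\le t\le T/2$, are determined by $g(0)$ and are uniformly equivalent to it, and $R+\Lambda\ge4n/T$. The $L^1$ Sobolev inequality of $g(0)$ therefore gives \eqref{iso} for these times, after increasing $A$. Now \eqref{sobolev} follows from \eqref{coarea}.

If $R>0$ at $t=0$, then $R\ge\min R(\cdot,0)>0$ for all $t$. So $R+\Lambda\le CR$, and $\Lambda$ can be dropped after increasing $A$ again.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor1}]
H\"older's inequality gives
\[
\int_E\sqrt{R+\Lambda}\le\Big(\int_E(R+\Lambda)^{n/2}\Big)^{1/n}|E|^{\frac{n-1}n},
\]
and (1) follows from \eqref{iso}. For (2), apply \eqref{sobolev} to $|\phi|^{q(n-1)/(n-q)}$ and use H\"older's inequality.
\end{proof}

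\section{\bf Ancient flows and shrinking solitons}\label{sec ancient}

In this section $g(t)$ is as in Theorem \ref{ancient}. By Theorem A.1, $R\ge0$. It suffices to prove \eqref{MS} at $t=0$, the argument at other times being the same. Fix $r>0$ and $k>0$, and let $I=[-nr^2,0]$. By Theorem A.3, there is a smooth proper function $\rho\ge1$ on $M\times I$ with
\begin{equation}\label{rho}
|\Box\rho|\le C,\qquad |\nabla\rho|^2\le C\rho,\qquad \int e^{-\rho}\le C .
\end{equation}
Let $\chi:[0,\infty)\to[0,1]$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $L\ge1$ put $\eta=\chi(\rho/L)$ and $\zeta=\eta^4$. By \eqref{rho},
\begin{equation}\label{cutoff}
|\nabla\eta|^2\le\frac CL,\qquad |\Box\zeta|\le\frac{C\eta^2}L,\qquad |\nabla\zeta|^2\le\frac{C\zeta\eta^2}L .
\end{equation}
Here and below, constants are independent of $L$.

Let $u_0$ be a smooth, positive, bounded probability density at $t=0$ with
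\begin{equation}\label{data}
\int\big(\rho+|\nabla\ln u_0|^2+R\big)u_0<\infty .
\end{equation}
Let $u=e^{-f}$ be the minimal positive solution of the conjugate heat equation on $M\times I$ with $u(\cdot,0)=u_0$. It is the increasing limit of Dirichlet solutions on an exhaustion of $M$. Hence $\int u\le1$, and $u$ is bounded because $R\ge0$. Note that $X\ge k>0$.

\begin{lemm}\label{apriori}
We have $\int u=1$ on $I$, and $\sup_I\int|f|u<\infty$. For every $1<p<2$,
\begin{equation}\label{finite}
\int_I\int\big(X^{p/2-1}Q_p+X^{p/2+1}\big)u\,dt<\infty .
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{ddt} and \eqref{cutoff}, $\frac d{dt}\int\zeta u=O(1/L)$. Letting $L\to\infty$ gives $\int u=1$.

The function $\rho_L=\int_0^\rho\chi(y/L)\,dy$ is constant outside a compact set, and $|\Box\rho_L|\le C$. Hence $|\frac d{dt}\int\rho_Lu|\le C$, and $\int\rho u$ is bounded on $I$. Since $f$ is bounded below and $fu\le\rho u+e^{-\rho}$, the integral $\int|f|u$ is bounded as well.

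Fix $1<p<2$. By \eqref{ddt}, \eqref{Lp}, \eqref{cutoff} and $Q_p\ge(2-p)|\beta|^2$,
\begin{align*}
\frac d{dt}\int\zeta X^{p/2}u
&=\int\Big(p\zeta X^{p/2-1}Q_p-2pX^{(p-1)/2}\langle\beta,\nabla\zeta\rangle+X^{p/2}\Box\zeta\Big)u\\
&\ge\int\Big(\frac12\zeta X^{p/2-1}Q_p-C\eta^2X^{p/2}\Big)u .
\end{align*}
By \eqref{divp}, \eqref{CS} and $|\nabla f|^2\le X$,
\begin{align*}
\int\zeta X^{p/2+1}u&=\int X^{p/2}\Big(\zeta(Z_p+k)+\langle\nabla\zeta,\nabla f\rangle\Big)u\\
&\le\frac12\int\zeta X^{p/2+1}u+C\int\big(\zeta X^{p/2-1}Q_p+\eta^2X^{p/2}\big)u .
\end{align*}
Since $2(p+2)/p\ge4$, Young's inequality gives $\eta^2X^{p/2}\le\varepsilon\zeta X^{p/2+1}+C_\varepsilon$. Taking $\varepsilon$ small, we obtain, for some $c>0$,
\[
\frac d{dt}\int\zeta X^{p/2}u\ge c\int\zeta\big(X^{p/2-1}Q_p+X^{p/2+1}\big)u-C .
\]
Integrate over $I$, use \eqref{data}, and let $L\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{ancient}]
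We first show that \eqref{key1} holds for the solution $u$ above, with $t_0=0$. Let $\mathcal G_L$ be the integral \eqref{G} with the extra weight $\zeta$. Fix $0<\theta_1<\frac12$ and put $q=p(\theta_1)<2$. We repeat the proof of Proposition \ref{key}, using \eqref{ddt} and the pointwise relations \eqref{Lf}, \eqref{Lp} and \eqref{pointdiss}. The only new terms are those containing $\Box\zeta$ or $\nabla\zeta$. Their coefficients are bounded. Moreover $X\ge k$, so powers of $X$ with exponents depending on $p\le q$ are bounded by constant multiples of those with $p=q$. Thus
\begin{align*}
\mathcal G_L(\theta_1)-\mathcal G_L(0)\le C\int_I\int\Big[&\big(|f|+X^{q/2}\big)|\Box\zeta|\\
&+\big(X^{(q-1)/2}|\beta|+X^{(q+1)/2}\big)|\nabla\zeta|\Big]u\,dt .
\end{align*}
By Lemma \ref{apriori} and \eqref{cutoff}, the right side is $O(L^{-1/2})$. Hence $\mathcal G(\theta_1)\le\mathcal G(0)$. Since $f$ is bounded below and $\int u=1$, Fatou's lemma allows us to let $\theta_1\to\frac12$. This proves \eqref{key1}, and therefore \eqref{key2}.

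In particular, $\F_2$ is finite at time $-s_*$. At that time, use $\eta^2u/\int\eta^2u$ as a test density in the definition of $\mu$, and let $L\to\infty$. This gives $\W_*\ge\nu_0$. So
\begin{equation}\label{last}
\int u_0\ln u_0+\nu_0\le n\Big(r\int\sqrt{|\nabla u_0|^2+(R+k)u_0^2}-1-\ln(c_nr)+ekr^2\Big).
\end{equation}

Now let $\phi\in C_c^\infty(M)$ be a probability density. Choose $w=\sum_j\varepsilon_j\chi_j^2$, where $\{\chi_j\}$ is a locally finite partition of unity with compact supports. Then $|\nabla w|^2/w\le4\sum_j\varepsilon_j|\nabla\chi_j|^2$. If the numbers $\varepsilon_j>0$ tend to zero fast enough, $w$ is bounded and satisfies \eqref{data}. The same is then true of $u_0=(\phi+\varepsilon w)/(1+\varepsilon\int w)$. Also $w\ln w$ is integrable, as in Lemma \ref{apriori}. Letting $\varepsilon\to0$, we see that \eqref{last} holds with $\phi$ in place of $u_0$, for all $r,k>0$.

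Let $k\to0$ and minimize over $r$. The result is
\[
\int\phi\ln\phi+\nu_0\le n\ln\Big(\frac1{c_n}\int\sqrt{|\nabla\phi|^2+R\phi^2}\Big).
\]
Approximating characteristic functions as in Section \ref{sec iso}, we get
\[
|\partial E|+\int_E\sqrt R\ge c_ne^{\nu_0/n}|E|^{\frac{n-1}n}
\]
for every bounded open set $E$ with smooth boundary. Then \eqref{MS} follows from \eqref{coarea}. The last assertion of the theorem follows from Theorem A.3(2).
\end{proof}

\section{\bf Appendix}

We state here the known results used above.

\medskip
\noindent{\em {\bf Theorem A.1.} Along a Ricci flow on a closed manifold, $\min R$ is nondecreasing, and $R\ge-\frac n{2t}$ if the flow starts at $t=0$. Every complete ancient Ricci flow has $R\ge0$ (B.-L. Chen \cite{C}).}

\medskip
\noindent{\em {\bf Theorem A.2 (\cite{P,HN,Ba}).} On a closed manifold, $\mu(g,\tau)$ is bounded below for $\tau$ in a compact subset of $(0,\infty)$. Along a Ricci flow on a closed manifold, the Nash entropy based at $(y,t_0)$ satisfies $\N_y(\tau)\ge\mu(g(t_0-\tau),\tau)$.}

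\medskip
\noindent{\em {\bf Theorem A.3.}
\begin{enumerate}
\item {\bf (Shi \cite{S}, Tam \cite{T})} A complete manifold with bounded curvature carries a smooth function $\rho_0$ with $1+d(o,\cdot)\le\rho_0\le C+d(o,\cdot)$ and $|\nabla\rho_0|+|\nabla^2\rho_0|\le C$. If a complete ancient flow has bounded curvature on compact time intervals, then $|\nabla\Ric|$ is also bounded on such intervals.
\item {\bf (Cao--Zhou \cite{CZ}, Li--Wang \cite{LW})} Let $(M,g,f_0)$ be complete, with $\Ric+\nabla^2f_0=\frac12g$ and $R+|\nabla f_0|^2=f_0$. Then $f_0\ge\frac14(d(o,\cdot)-C)_+^2$, and $|B(o,r)|\le Cr^n$. Let $g(t)=(1-t)\Phi_t^*g$ be the associated Ricci flow. The function $F=(1-t)\Phi_t^*f_0$ satisfies $\Box F=-\frac n2$ and $|\nabla F|^2\le F$. For all $t$, $\nu(g(t))$ equals the entropy $\ln\int(4\pi)^{-n/2}e^{-f_0}dV_g$ of the soliton.
\end{enumerate}}

In case (2), the function $\rho=1+F$ satisfies \eqref{rho}. In case (1), on a compact time interval the metrics are uniformly equivalent, their connections differ by bounded tensors, and volumes grow at most exponentially. So a large constant multiple of $\rho_0$ satisfies \eqref{rho}.

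\end{document}
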